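\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb, amsmath, amsthm, enumitem}
\usepackage[colorlinks=true, linkcolor=black, citecolor=black, urlcolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{thmintro}{Theorem}
\newtheorem{corintro}[thmintro]{Corollary}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{notation}[thm]{Notation}
\newtheorem{remintro}[thmintro]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\MCG}{\mathcal{MCG}}
\newcommand{\dist}{\mathrm{d}}
\newcommand{\Gal}{\operatorname{Gal}}
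\newcommand{\Stab}[2]{\operatorname{Stab}_{#1}(#2)}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\ov}[1]{\overline{#1}}
\renewcommand{\hat}{\widehat}

\title[A Galois obstruction to residual finiteness]{A Galois obstruction to residual finiteness, and applications to Dehn filling quotients and rank one lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that the Galois action on \'etale fundamental groups obstructs residual finiteness of Dehn fillings and separability of quasiconvex subgroups. As a first application, we prove that the hyperbolic groups obtained from the pure mapping class group of the five-punctured sphere by killing suitable powers of Dehn twists, and then any sufficiently deep finite-index subgroups of the curve stabilisers, are not residually finite. Residual finiteness of these groups is needed in the conditional construction of hyperbolic quotients of mapping class groups by Behrstock, Hagen, Martin and Sisto. As a second application, we prove that for $n\ge 2$ every arithmetic lattice of simplest type in $\mathrm{PU}(n,1)$, and every lattice in $\mathrm{PSp}(n,1)$ or $F_4^{-20}$, contains a convex cocompact subgroup of infinite index which surjects onto all finite quotients. In particular, there are linear hyperbolic groups with non-separable quasiconvex subgroups.
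\end{abstract}

\maketitle

\section*{Introduction}
Dehn filling \cite{Osin,GrovesManning} produces hyperbolic quotients of relatively hyperbolic groups, and much effort has gone into finding its analogue for mapping class groups. The quotients by large powers of Dehn twists were shown to be acylindrically hyperbolic in \cite{DHS} and hierarchically hyperbolic in \cite{BHMS}. For the five-punctured sphere $S_5$ they are hyperbolic, and Mangioni and Sisto have recently described their torsion and automorphisms \cite{MS}.

These quotients are the first step of a programme of Behrstock, Hagen, Martin and Sisto \cite{BHMS}, whose goal is a non-elementary hyperbolic quotient of every mapping class group. After the powers of Dehn twists, one kills deep finite-index subgroups of the groups attached to subsurfaces of complexity one, then of complexity two, and so on. At each stage the groups attached to the smallest remaining subsurfaces are hyperbolic, and one needs them to be residually finite in order to continue. Under this assumption the programme also gives separability of convex cocompact subgroups \cite{BHMS}, and it underlies Wilton's conditional proof of the congruence subgroup property \cite{Wilton}.

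A hyperbolic group which is not residually finite has recently been announced \cite{OpenAI}. This does not decide the fate of the programme, which only involves certain specific groups. Whether those are residually finite is left open in the introduction of \cite{BHMS}, where their study is proposed as a problem. The first two stages involve cyclic groups and virtual surface groups, and cause no trouble. We show that residual finiteness fails at the third stage.

Let $G$ be the pure mapping class group of $S_5$, let $DT_N$ be generated by the $N$-th powers of all Dehn twists, and set $G_N=G/DT_N$. There are ten $G$-orbits of curves. Choose a curve in each, and let $H_1,\ldots,H_{10}\le G_N$ be the images of their stabilisers.

\begin{thmintro}\label{thmintro:mcg}
Let $N$ be a positive multiple of $5$. There exists a finite set $\F\subset G_N-\{1\}$ such that, for all finite-index normal subgroups $K_i\unlhd H_i$ disjoint from $\F$, the group
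$$G_N/\ncl{K_1,\ldots,K_{10}}$$
is hyperbolic and not residually finite.
\end{thmintro}

\noindent Up to finite index and finite kernels, fillings of this form are the groups that the third stage of the programme attaches to five-holed spheres. Such subsurfaces occur in all closed surfaces of genus at least three, and in all spheres with at least six punctures. We stress that the theorem covers \emph{every} sufficiently deep choice of the $K_i$. Such choices exist because the $H_i$ are virtual surface groups. Choosing the $K_i$ symmetrically, one gets hyperbolic quotients of $\MCG(S_5)$, and of the braid group $B_4$, which are not residually finite.

The obstruction comes from arithmetic, and it is not special to mapping class groups. Recall that a subgroup is \emph{separable} if it is an intersection of finite-index subgroups. Quasiconvex subgroups of cubulated hyperbolic groups are separable \cite{HaglundWise,Agol}, and so are geometrically finite subgroups of arithmetic lattices of simplest type in $\mathrm{SO}(n,1)$ \cite{BHW}. We prove that the analogous statement fails in all the other rank one geometries.

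\begin{thmintro}\label{thmintro:lattices}
Let $n\ge 2$, and let $\Gamma$ be an arithmetic lattice of simplest type in $\mathrm{PU}(n,1)$, or any lattice in $\mathrm{PSp}(n,1)$ or $F_4^{-20}$. Then:
\begin{enumerate}
\item\label{item:lat1} $\Gamma$ contains a non-separable convex cocompact subgroup, which is a free product of three closed surface groups;
\item\label{item:lat2} $\Gamma$ contains a convex cocompact subgroup of infinite index which surjects onto every finite quotient of $\Gamma$;
\item\label{item:lat3} if $\Gamma\le \mathrm{PU}(n,1)$ is cocompact and torsion-free, then it has hyperbolic Dehn fillings, along the stabilisers of three complex lines, which are not virtually torsion-free.
\end{enumerate}
\end{thmintro}

\noindent Agol, Groves and Manning proved that, if all hyperbolic groups were residually finite, then all their quasiconvex subgroups would be separable \cite{AGM}. By Theorem~\ref{thmintro:lattices}, this implication fails for individual groups. To our knowledge, the cocompact lattices above are the first residually finite hyperbolic groups known to contain a non-separable quasiconvex subgroup. In the presence of the congruence subgroup property, a statement like item~\eqref{item:lat2} is a familiar consequence of strong approximation. Here it holds even for the lattices in $\mathrm{PU}(n,1)$, which virtually surject onto $\Z$ and so do not have that property.

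Theorem~\ref{thmintro:lattices} follows from a general criterion. An \emph{algebraic polygon} in a variety is a null-homotopic loop made of finitely many paths, each running inside a $\pi_1$-injective closed algebraic curve. The fundamental groups of these curves are its \emph{side groups}; see Definition~\ref{defn:polygon}.

\begin{thmintro}\label{thmintro:criterion}
Let $X$ be a smooth connected quasi-projective complex variety, let $\Gamma=\pi_1(X)$, and let $H_1,\ldots,H_k\le\Gamma$ be the side groups of an algebraic polygon in $X$.
\begin{enumerate}
\item\label{item:crit1} Suppose that $\Gamma$ acts properly by isometries on a proper hyperbolic space, and that the $H_i$ are convex cocompact with pairwise disjoint limit sets. Then there are finite-index subgroups $K_i\le H_i$ such that $\langle K_1,\ldots,K_k\rangle\cong K_1*\cdots*K_k$ is convex cocompact and not separable.
\item\label{item:crit2} Suppose that $\Gamma$ is hyperbolic relative to $\{H_1,\ldots,H_k\}$. Then it has arbitrarily long Dehn fillings which are hyperbolic and not virtually torsion-free.
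\end{enumerate}
\end{thmintro}

\noindent The criterion also applies to the groups $G_N$, whose quasiconvex subgroups appear in the conditional separability theorem of \cite{DHS}.

\begin{corintro}\label{corintro:qcerf}
For every positive multiple $N$ of $5$, the hyperbolic group $\MCG(S_5)/DT_N$ contains a non-separable quasiconvex subgroup.
\end{corintro}

\subsection*{Outline and strategies}
Section~\ref{sec:background} collects what we need about profinite topologies, Dehn fillings, and ping-pong.

In Section~\ref{sec:polygons} we prove Theorem~\ref{thmintro:criterion}. An algebraic polygon is defined over a finitely generated field, and the Galois group of this field moves each side to a profinite path in the same curve. The new polygon is still null-homotopic, which gives a relation $h_1\cdots h_k=1$ in $\hat\Gamma$ with $h_i\in\hat H_i$. The $h_i$ can be taken arbitrarily close to the identity, while the Mordell--Weil theorem lets us keep $h_1$ non-trivial. Every finite quotient of $\Gamma$ must respect this relation, whereas free products and long Dehn fillings treat the side groups independently.

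In Section~\ref{sec:lattices} we find algebraic triangles in ball quotients and deduce Theorem~\ref{thmintro:lattices}. To pass from a non-separable subgroup to a dense one we use a variant of an argument of Long \cite{Long} and Niblo--Williams \cite{NibloWilliams}.

In Section~\ref{sec:mcg} we prove Corollary~\ref{corintro:qcerf} and Theorem~\ref{thmintro:mcg}. Here the polygon is a pentagon in the boundary of moduli space, and the resulting relation is the pentagon equation of Drinfeld and Ihara \cite{Drinfeld,Ihara94}. Theorem~\ref{thmintro:criterion} only provides some fillings which are not residually finite, because one kernel is chosen after the others. To treat all long fillings we keep track of the cyclotomic character, and show that the pentagon equation would force a loxodromic element of a triangle group to have order dividing $N$.

Our arithmetic inputs are classical. The use of Mordell--Weil is Grothendieck's argument for the injectivity part of the section conjecture \cite{Grothendieck}. The profinite curve complex is also known to have Galois symmetries with no discrete counterpart, see \cite{Lochak}. What is new is playing these facts against negative curvature. Nothing below relies on \cite{OpenAI}.

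\begin{remintro}[What is not proved]
We do not decide whether mapping class groups of genus at least three have infinite hyperbolic quotients, as these might arise from a different construction. Neither do we answer Reid's question on the separability of convex cocompact subgroups of mapping class groups \cite[Question 3.5]{Reid}: the subgroup in Corollary~\ref{corintro:qcerf} is generated by images of reducible elements.
\end{remintro}

\section{Background}\label{sec:background}

\subsection{Profinite topology}
We write $\hat\Gamma$ for the profinite completion of a group $\Gamma$. If $K\le \Gamma$ has finite index, we regard $\hat K$ as an open subgroup of $\hat \Gamma$. The \emph{closure} $\ov L$ of a subgroup $L\le\Gamma$ is the subgroup of all $g\in \Gamma$ such that $\phi(g)\in\phi(L)$ for every homomorphism $\phi$ from $\Gamma$ to a finite group. Thus $L$ is separable if and only if $\ov L=L$.

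\begin{rem}\label{rem:overgroup}
If $L\le\Gamma_0\le\Gamma$, then the closure of $L$ in $\Gamma_0$ is contained in its closure in $\Gamma$, as one sees by restricting homomorphisms. In particular, non-separable subgroups of $\Gamma_0$ are non-separable in $\Gamma$.
\end{rem}

\subsection{Dehn fillings}
Let $\Gamma$ be a finitely generated group which is hyperbolic relative to $\{H_1,\ldots,H_m\}$. Given $K_i\unlhd H_i$, the associated \emph{Dehn filling} is the quotient $\pi\colon\Gamma\to\Gamma/\ncl{K_1,\ldots,K_m}$. A property holds for \emph{all sufficiently long} fillings if there is a finite set $\F\subset\Gamma-\{1\}$ such that it holds whenever all the $K_i$ avoid $\F$. It holds for \emph{arbitrarily long} fillings if, for every such $\F$, it holds for some choice of $K_i$ avoiding $\F$. These notions do not change if the $H_i$ are replaced by conjugates.

\begin{thm}[{\cite[Theorem 1.1 and Corollary 1.2]{Osin}}]\label{thm:osin}
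Let $A\subset\Gamma-\{1\}$ be finite. For all sufficiently long fillings $\pi$, the maps $H_i/K_i\to\pi(\Gamma)$ are injective and $1\notin\pi(A)$. If moreover all $H_i/K_i$ are finite, then $\pi(\Gamma)$ is hyperbolic.
\end{thm}

\noindent For Theorem~\ref{thmintro:mcg} we also need to know that a polygon of peripheral elements in a long filling has short sides.

\begin{lem}\label{lem:short_sides}
Let $i_1,\ldots,i_k\in\{1,\ldots,m\}$ be distinct. There exists a finite set $B\subset H_{i_1}$ such that the following holds for all sufficiently long fillings $\pi$. If $h_j\in \pi(H_{i_j})$ and $h_1\cdots h_k=1$, then $h_1\in\pi(B)$.
\end{lem}

\begin{proof}
Fix a finite relative presentation of $\Gamma$, with set of relators $\mathcal R$, and let $M$ be the maximal length of a relator. By \cite[Lemma 5.3]{Osin} and its proof, for all sufficiently long fillings the image of $\mathcal R$ gives a presentation of $\pi(\Gamma)$ relative to $\{H_i/K_i\}$ which satisfies a linear relative isoperimetric inequality, with a constant $C$ independent of the filling. Let $B$ be the set of products of at most $MCk$ elements of $H_{i_1}$ which occur as letters in $\mathcal R^{\pm1}$, including the empty product.

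Suppose that $h_1\ne1$. After deleting trivial letters, $h_1\cdots h_k$ labels a cycle of length at most $k$ in the relative Cayley graph of $\pi(\Gamma)$. Since the indices are distinct, the edge labelled $h_1$ is an isolated component of this cycle. The proof of \cite[Lemma 2.7]{Osin} expresses the label of such a component as a product of at most $MCk$ letters which belong to the same peripheral subgroup and occur in the relators or their inverses. Hence $h_1\in\pi(B)$.
\end{proof}

\noindent Our peripheral structures will all come from the following standard observation.

\begin{lem}\label{lem:relhyp}
Let $\Gamma$ act geometrically on a $\mathrm{CAT}(-1)$ space, and let $Z_1,\ldots,Z_m$ be closed convex subsets in distinct $\Gamma$-orbits. Suppose that $H_i=\Stab{\Gamma}{Z_i}$ acts cocompactly on $Z_i$, and that any two distinct sets of the form $gZ_i$ share at most one point. Then $\Gamma$ is hyperbolic relative to $\{H_1,\ldots,H_m\}$, and the $H_i$ have pairwise disjoint limit sets.
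\end{lem}

\begin{proof}
The group $\Gamma$ is hyperbolic and the $H_i$ are quasiconvex. If $gH_ig^{-1}\cap H_j$ is infinite then it contains a loxodromic element, whose axis lies in both $gZ_i$ and $Z_j$. Hence $gZ_i=Z_j$, so that $i=j$ and $g\in H_i$. The collection is therefore almost malnormal, and \cite[Theorem 7.11]{Bowditch} applies. Finally, quasiconvex subgroups with finite intersection have disjoint limit sets.
\end{proof}

\subsection{Ping-pong}
Let $Z$ be a proper geodesic hyperbolic space, with a basepoint $o$ and Gromov compactification $\ov Z=Z\cup\partial Z$. A finitely generated group acting on $Z$ by isometries is \emph{convex cocompact} if its orbit maps are quasi-isometric embeddings. We use the following form of the usual combination argument, compare \cite{Gitik}.

\begin{lem}\label{lem:chain}
Let $\mathcal U$ be a finite family of subsets of $\ov Z$ with pairwise disjoint closures. There exists $D>0$ with the following property. Let $\gamma_1,\ldots,\gamma_r$ be isometries with $\dist(o,\gamma_io)\ge D$, and suppose that $\gamma_i^{-1}o$ and $\gamma_{i+1}o$ lie in two different members of $\mathcal U$, for all $i<r$. Then
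$$\dist(o,\gamma_1\cdots\gamma_ro)\ge\frac12\sum_{i=1}^r\dist(o,\gamma_io).$$
\end{lem}

\begin{proof}
Let $\delta$ be a constant for the four-point condition. By compactness, there is $R$ such that $(z\cdot z')_o\le R$ whenever $z,z'\in Z$ lie in different members of $\mathcal U$. Choose $D>4(R+\delta)$, and set $z_i=\gamma_1\cdots\gamma_io$, so that $(z_{i-1}\cdot z_{i+1})_{z_i}\le R$.

We check by induction that $(z_0\cdot z_{i+1})_{z_i}\le R+\delta$, the case $i=0$ being trivial. The inductive hypothesis gives
$$(z_0\cdot z_{i-1})_{z_i}=\dist(z_{i-1},z_i)-(z_0\cdot z_i)_{z_{i-1}}>R+\delta,$$
while the four-point condition gives $\min\{(z_0\cdot z_{i-1})_{z_i},(z_0\cdot z_{i+1})_{z_i}\}\le R+\delta$. This completes the induction. Hence $\dist(z_0,z_{i+1})\ge\dist(z_0,z_i)+\dist(z_i,z_{i+1})-2(R+\delta)$, and the lemma follows by summing over $i$.
\end{proof}

\section{Algebraic polygons}\label{sec:polygons}
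In this section $X$ is a smooth connected quasi-projective complex variety. Paths are concatenated from left to right.

\begin{defn}\label{defn:polygon}
An \emph{algebraic polygon} in $X$ consists of smooth connected projective curves $C_1,\ldots,C_k$ of positive genus, $\pi_1$-injective morphisms $\iota_i\colon C_i\to X$, and paths $p_i$ in $C_i$, say from $a_i$ to $b_i$, such that:
\begin{itemize}
\item the concatenation $\iota_1(p_1)\cdots\iota_k(p_k)$ is defined, and is a null-homotopic loop in $X$;
\item $p_1$ is not a null-homotopic loop in $C_1$.
\end{itemize}
Let $\Gamma=\pi_1(X,\iota_1(a_1))$ and $q_i=\iota_1(p_1)\cdots\iota_i(p_i)$, with $q_0$ the constant path. The \emph{side group} $H_i\le\Gamma$ is the image of $\pi_1(C_i,a_i)$ under $h\mapsto q_{i-1}\iota_i(h)q_{i-1}^{-1}$.
\end{defn}

\noindent We identify $H_i$ with $\pi_1(C_i,a_i)$, and write $\theta_i\colon\hat H_i\to\hat\Gamma$ for the map induced by the inclusion. We do not assume that $\theta_i$ is injective.

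\subsection{The Galois action on paths}
We recall some facts on \'etale fundamental groupoids, for which see \cite{SGA1} and \cite[Section 10]{Deligne}. Let $E\subset\CC$ be a field, with algebraic closure $\ov E\subset\CC$, and let $Y$ be a smooth geometrically connected variety over $E$. For $a,b\in Y(E)$, let $\hat\pi_1(Y;a,b)$ be the profinite set of \'etale paths from $a$ to $b$ in $Y_{\ov E}$.
\begin{enumerate}[label=(G\arabic*)]
\item\label{G1} The set $\hat\pi_1(Y;a,b)$ is the profinite completion of the set of homotopy classes of paths from $a$ to $b$ in $Y(\CC)$. In particular, $\hat\pi_1(Y;a,a)$ is the profinite completion of $\pi_1(Y(\CC),a)$.
\item\label{G2} The group $\Gal(\ov E/E)$ acts continuously on $\hat\pi_1(Y;a,b)$. The action commutes with concatenation, and with the maps induced by morphisms defined over $E$.
\item\label{G3} Let $Y'\to Y$ be a finite \'etale cover defined over $E$. Lifting a path $p\in\hat\pi_1(Y;a,b)$ gives a bijection between the fibres over $a$ and $b$ in $Y'(\ov E)$. If $\sigma(p)=p$, then this bijection commutes with $\sigma$.
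\end{enumerate}
The next lemma is due to Grothendieck \cite{Grothendieck}, and we include its short proof.

\begin{lem}\label{lem:no_fixed_path}
Let $E\subset \CC$ be finitely generated over $\Q$, let $C$ be a smooth projective geometrically connected curve of positive genus over $E$, and let $a\ne b\in C(E)$. Then no element of $\hat\pi_1(C;a,b)$ is fixed by an open subgroup of $\Gal(\ov E/E)$.
\end{lem}

\begin{proof}
Suppose that $p$ is such an element. Replacing $E$ by a finite extension, we can assume that $p$ is fixed by the whole Galois group. Let $j\colon C\to A$ be the embedding of $C$ in its Jacobian such that $j(a)=0$. For $n\ge1$, multiplication by $n$ is a finite \'etale cover $A\to A$ defined over $E$. By \ref{G2} and \ref{G3}, the lift of $j(p)$ starting at $0$ ends at a point $b_n\in A(E)$, and $nb_n=j(b)$. Thus $j(b)$ is divisible in $A(E)$ by every $n$. However $A(E)$ is finitely generated, by the Mordell--Weil theorem for finitely generated fields \cite{LangNeron}. Hence $j(b)=0$, contradicting that $a\neq b$.
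\end{proof}

\subsection{Relations that hold in all finite quotients}
The following proposition is the core of the paper.

\begin{prop}\label{prop:key}
Let $H_1,\ldots,H_k\le\Gamma$ be the side groups of an algebraic polygon, and let $J_i\le H_i$ be finite-index subgroups. Then there exist a finite-index subgroup $K\le J_1$, normal in $H_1$, and an element $g\in J_1-K$, such that
$$g\in\ov{\langle K,J_2,\ldots,J_k\rangle}.$$
\end{prop}

\begin{proof}
We first produce a relation in $\hat\Gamma$.

\begin{claim}\label{claim:relation}
There exist $h_i\in\hat J_i$ such that $h_1\ne1$ and $\theta_1(h_1)\cdots\theta_k(h_k)=1$.
\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:relation}]
We can assume that $a_1\ne b_1$. Indeed, otherwise $p_1$ is an essential loop, so by residual finiteness of surface groups it has a non-closed lift to some finite cover of $C_1$. Passing to this cover replaces $H_1$ by a finite-index subgroup, which we intersect with $J_1$, and does not affect the other side groups.

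The varieties $X$ and $C_i$, the morphisms $\iota_i$, and the points $a_i$ and $b_i$ are all defined over some finitely generated field $E\subset\CC$. For $\sigma\in\Gal(\ov E/E)$ set
$$h_i(\sigma)=\sigma(p_i)\,p_i^{-1},$$
which is an element of $\hat H_i$ by \ref{G1}. We have $\theta_i(h_i(\sigma))=q_{i-1}\,\iota_i(\sigma(p_i))\,q_i^{-1}$, so \ref{G2} gives
$$\theta_1(h_1(\sigma))\cdots\theta_k(h_k(\sigma))=\iota_1(\sigma(p_1))\cdots\iota_k(\sigma(p_k))\,q_k^{-1}=\sigma(q_k)\,q_k^{-1}.$$
This is trivial, because $q_k$ is null-homotopic.

Each map $\sigma\mapsto h_i(\sigma)$ is continuous and sends the identity to the identity. Hence there is an open subgroup $U\le\Gal(\ov E/E)$ such that $h_i(\sigma)\in\hat J_i$ for all $i$ and all $\sigma\in U$. By Lemma~\ref{lem:no_fixed_path} some $\sigma\in U$ moves $p_1$, and we set $h_i=h_i(\sigma)$.
\end{proof}

\noindent Since $h_1\ne1$, there is a finite-index subgroup $K\le J_1$, normal in $H_1$, such that $h_1\notin\hat K$. Choose $g\in J_1\cap h_1\hat K$, and notice that $g\notin K$. Let $\phi$ be a homomorphism from $\Gamma$ to a finite group, and extend it to $\hat\Gamma$. Then $\phi(g)\in\phi(\theta_1(h_1))\phi(K)$, while Claim~\ref{claim:relation} shows that $\phi(\theta_1(h_1))\in\phi(J_k)\cdots\phi(J_2)$. Therefore $\phi(g)\in\phi(\langle K,J_2,\ldots,J_k\rangle)$, as required.
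\end{proof}

\subsection{Non-separable subgroups and fillings}
We prove the first item of Theorem~\ref{thmintro:criterion} in a slightly more precise form, which we shall need in Section~\ref{sec:lattices}.

\begin{defn}\label{defn:pair}
Let $\Gamma$ act properly by isometries on a proper hyperbolic space. An \emph{inseparable pair} in $\Gamma$ is a pair of torsion-free convex cocompact subgroups $L\lneq L'$ such that $L'\le\ov L$ and $L'$ is a non-trivial free product.
\end{defn}

\begin{prop}\label{prop:pair}
Under the assumptions of Theorem~\ref{thmintro:criterion}.\eqref{item:crit1}, $\Gamma$ contains an inseparable pair $L\lneq L'$, where $L=K_1*\cdots*K_k$ for some finite-index subgroups $K_i\le H_i$.
\end{prop}

\begin{proof}
Notice that $k\ge2$, because $\iota_1$ is $\pi_1$-injective. As the limit sets are disjoint and the action is proper, there is a ball $O$ around $o$ such that the sets $H_io-O$ have disjoint closures in $\ov Z$. Let $D$ be the constant of Lemma~\ref{lem:chain} for this family. Since $H_i$ is residually finite, it has a finite-index subgroup $J_i$ whose non-trivial elements move $o$ outside $O$, and by at least $D$.

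Let $K_i\le J_i$ be any finite-index subgroups. Lemma~\ref{lem:chain} applies to the syllables of every reduced word in $K_1*\cdots*K_k$. Since each $K_i$ is convex cocompact, this free product embeds in $\Gamma$ with convex cocompact image. Now let $K$ and $g$ be given by Proposition~\ref{prop:key}, and set
$$L=K*J_2*\cdots*J_k,\qquad L'=\langle K,g\rangle*J_2*\cdots*J_k.$$
Then $g\notin L$ by uniqueness of normal forms in $L'$, while $L'=\langle L,g\rangle\le\ov L$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmintro:criterion}]
Only item~\eqref{item:crit2} is left. Let $\F\subset\Gamma-\{1\}$ be any finite set, which we enlarge so that Theorem~\ref{thm:osin} applies to the fillings avoiding it. Choose finite-index normal subgroups $J_i\unlhd H_i$ disjoint from $\F$, and let $K$ and $g$ be given by Proposition~\ref{prop:key}. The filling
$$\pi\colon\Gamma\to\Gamma/\ncl{K,J_2,\ldots,J_k}$$
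is hyperbolic, and the finite group $H_1/K$ embeds in it. Hence $\pi(g)$ is a non-trivial element of finite order. On the other hand, every finite quotient of $\pi(\Gamma)$ kills $\langle K,J_2,\ldots,J_k\rangle$, and therefore kills $g$. So $\pi(g)$ lies in every finite-index subgroup of $\pi(\Gamma)$.
\end{proof}

\section{Rank one lattices}\label{sec:lattices}
Here we prove Theorem~\ref{thmintro:lattices}. We refer to \cite{PR} for the standard facts on arithmetic groups that we use.

\subsection{Triangles in ball quotients}

\begin{notation}\label{notation:simplest}
Let $E_0$ be a totally real number field, and let $E\subset\CC$ be a totally imaginary quadratic extension of it. Let $V$ be a Hermitian space over $E$ of dimension $n+1\ge3$, with signature $(n,1)$ at the given real place of $E_0$ and definite at all the others. A lattice in $\mathrm{PU}(n,1)$ is \emph{arithmetic of simplest type} if, for some such $V$, it is commensurable with the image of an arithmetic subgroup of $\mathrm{SU}(V)$.

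Negative vectors in $V$ define the \emph{rational points} of the complex hyperbolic space $\HH^n_\CC$, and two-dimensional subspaces $V'\le V$ of signature $(1,1)$ define its \emph{rational lines}. If $V'$ is anisotropic then arithmetic subgroups of $\mathrm{SU}(V')$ are cocompact, so the stabiliser in the lattice of the corresponding line acts cocompactly on it.
\end{notation}

\begin{lem}\label{lem:triangle}
Let $\Gamma\le\mathrm{PU}(n,1)$ be arithmetic of simplest type. There exist points $x_1,x_2,x_3\in\HH^n_\CC$, not contained in a complex line, such that for $i\in\Z/3\Z$ the stabiliser of the complex line $\ell_i$ through $x_i$ and $x_{i+1}$ acts cocompactly on $\ell_i$. If $\Gamma$ is cocompact, the three lines can be chosen in distinct $\Gamma$-orbits.
\end{lem}

\begin{proof}
Suppose first that $\Gamma$ is cocompact, or equivalently that $V$ is anisotropic. Then every rational line has cocompact stabiliser, so its orbit is locally finite. In particular, only finitely many lines in a given orbit pass through a given point. Fix a rational point $x_3$. Infinitely many rational lines pass through it, so we can choose two of them, $\ell_2$ and $\ell_3$, in distinct orbits. Fix a rational point $x_1\in\ell_3-\{x_3\}$. As $x_2$ ranges over the rational points of $\ell_2-\{x_3\}$, the lines through $x_1$ and $x_2$ are pairwise distinct, so one of them lies in a third orbit.

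If $V$ is isotropic then $E_0=\Q$. Let $p$ be a prime which is inert in $E$. Hermitian spaces over $E\otimes\Q_p$ are classified by dimension and discriminant, so $V\otimes\Q_p$, which has dimension at least three, contains an anisotropic plane. Choose three pairwise independent vectors in this plane. Spanning an anisotropic plane is an open condition on pairs of vectors in $V\otimes\Q_p$. By weak approximation there are therefore $v_1,v_2,v_3\in V$, negative and linearly independent in $V\otimes\R$, any two of which span an anisotropic plane. We let $x_i$ be the point defined by $v_i$.
\end{proof}

\begin{prop}\label{prop:lattice_pair}
Every lattice $\Gamma$ as in Theorem~\ref{thmintro:lattices} contains an inseparable pair $L\lneq L'$ in which $L$ is a free product of three closed surface groups. Moreover, Theorem~\ref{thmintro:lattices}.\eqref{item:lat3} holds.
\end{prop}

\begin{proof}
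\textbf{Complex case.} By Remark~\ref{rem:overgroup} and Selberg's lemma we can assume that $\Gamma$ is torsion-free. Then $X=\Gamma\backslash\HH^n_\CC$ is a smooth quasi-projective variety \cite{BailyBorel}. Let $x_i$ and $\ell_i$ be as in Lemma~\ref{lem:triangle}, and set $H_i=\Stab{\Gamma}{\ell_i}$. Each $C_i=H_i\backslash\ell_i$ is a compact Riemann surface of genus at least two. The natural map $C_i\to X$ is $\pi_1$-injective and holomorphic, and it is algebraic by Chow's theorem. The sides of the geodesic triangle with vertices $x_1,x_2,x_3$ lie in the $\ell_i$, so they project to an algebraic polygon with side groups $H_1,H_2,H_3$.

Any two of the $\ell_i$ meet inside $\HH^n_\CC$. As distinct projective lines share at most one point, the circles $\partial\ell_i$, which are the limit sets of the $H_i$, are pairwise disjoint. Hence Proposition~\ref{prop:pair} gives the required pair. If $\Gamma$ is cocompact, then it is hyperbolic relative to $\{H_1,H_2,H_3\}$ by Lemma~\ref{lem:relhyp}, and Theorem~\ref{thmintro:criterion}.\eqref{item:crit2} gives the required fillings.

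\medskip
\textbf{Quaternionic and octonionic cases.} Now $\Gamma$ is arithmetic \cite{Corlette,GromovSchoen}, so it comes from an algebraic group over a totally real field $E_0$ which is compact at all real places but one.

For $\mathrm{PSp}(n,1)$ this is, up to isogeny, the unitary group of a diagonal Hermitian form $h$ with coefficients in $E_0$, over a totally definite quaternion algebra. Any quadratic subfield $E$ of the algebra is totally imaginary, and the restriction of $h$ to $E^{n+1}$ is as in Notation~\ref{notation:simplest}.

For $F_4^{-20}$ it is the automorphism group of an Albert algebra. Over a number field, such an algebra consists of the $3\times3$ matrices over an octonion algebra which are self-adjoint for a diagonal form $h$ with coefficients in $E_0$ \cite{SV}. In our case the octonion algebra is totally definite, and $h$ is indefinite at exactly one real place. Let $E$ be a quadratic subfield of the octonion algebra. The stabiliser of the subalgebra of matrices with entries in $E$ has type $A_2\times A_2$, and one of its factors is isogenous to $\mathrm{SU}(E^3,h)$.

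In both cases $\Gamma$ contains a torsion-free arithmetic lattice of simplest type in $\mathrm{PU}(m,1)$, for some $m\ge2$, which preserves a totally geodesic copy of $\HH^m_\CC$. An inseparable pair in this subgroup is an inseparable pair in $\Gamma$, by Remark~\ref{rem:overgroup}.
\end{proof}

\subsection{Dense subgroups}
Together with Proposition~\ref{prop:lattice_pair}, the next statement completes the proof of Theorem~\ref{thmintro:lattices}. The idea is to multiply each generator of $\Gamma$ by a conjugate of an element of $\ov L-L$.

\begin{prop}\label{prop:dense}
Let $\Gamma$ be as in Theorem~\ref{thmintro:lattices}. Then $\Gamma$ contains a convex cocompact subgroup $M$ of infinite index such that $\ov M=\Gamma$.
\end{prop}

\begin{proof}
Let $Z$ be the symmetric space, let $L\lneq L'$ be an inseparable pair, and fix $g\in L'-L$.

\begin{claim}\label{claim:squeeze}
For every open set $U\subset\ov Z$ meeting $\partial Z$, there exists $a\in\Gamma$ such that every non-trivial element of $aL'a^{-1}$ maps $\ov Z-U$ into $U$.
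\end{claim}

\begin{proof}[Proof of Claim~\ref{claim:squeeze}]
The limit set of $L'$ is homeomorphic to its Gromov boundary, which is disconnected, so it is not the whole sphere $\partial Z$. The torsion-free group $L'$ acts freely and properly on the complement of its limit set in $\ov Z$. Hence there is an open set $U'\subset\ov Z$, meeting $\partial Z$, which is disjoint from all its translates by $L'-\{1\}$. Since $\Gamma$ is a lattice, it contains a loxodromic element with repelling point in $U'$ and attracting point in $U$. A large power $a$ of it maps $\ov Z-U'$ into $U$. Then $ala^{-1}(\ov Z-U)\subseteq al(U')\subseteq U$ for all $l\in L'-\{1\}$.
\end{proof}

\noindent Let $s_1,\ldots,s_m$ be non-trivial elements generating $\Gamma$. Their fixed sets in $\partial Z$ are nowhere dense, so there are points $\xi_j\in\partial Z$ such that the $2m$ points $\xi_j$ and $s_j^{-1}\xi_j$ are all distinct. Choose open neighbourhoods $U_j\subset \ov Z$ of the $\xi_j$ such that the $2m$ sets $U_j$ and $s_j^{-1}U_j$ have disjoint closures, and let $D$ be the constant of Lemma~\ref{lem:chain} for this family. The same $D$ works if we shrink the $U_j$, so we can assume that all $2m$ sets avoid the ball of radius $D$ around $o$. In particular $o,s_jo\notin U_j$.

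Let $L_j$, $L_j'$ and $g_j$ be the conjugates of $L$, $L'$ and $g$ by the element that Claim~\ref{claim:squeeze} provides for $U_j$. Set $\tau_j=g_js_j$, and
$$M=\langle L_1,\ldots,L_m,\tau_1,\ldots,\tau_m\rangle.$$
Then $\ov M$ contains $\ov{L_j}$, hence $g_j$, and hence $s_j$. Therefore $\ov M=\Gamma$.

We now show that $M$ is the free product of the $L_j$ and of a free group on the $\tau_j$, and that it is convex cocompact. Consider a non-empty reduced word whose letters are non-trivial elements of the $L_j$ and the $\tau_j^{\pm1}$. Cut it between any two consecutive letters, except where $\tau_j^{-1}$ is followed by a letter of $L_j$, or a letter of $L_j$ is followed by $\tau_j$. Each piece has the form
$$\gamma=\tau_j^{-\epsilon}\,l\,\tau_j^{\eta}=s_j^{-\epsilon}\,\big(g_j^{-\epsilon}\,l\,g_j^{\eta}\big)\,s_j^{\eta},$$
where $\epsilon,\eta\in\{0,1\}$, $l\in L_j$, and $l\ne1$ if $\epsilon=\eta$. As $g_j\notin L_j$, the element in brackets is a non-trivial element of $L_j'$. It follows that
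$$\gamma o\in s_j^{-\epsilon}U_j\qquad\text{and}\qquad\gamma^{-1}o\in s_j^{-\eta}U_j,$$
and in particular $\dist(o,\gamma o)\ge D$. If the next piece has parameters $j',\epsilon',\eta'$, then $(j,\eta)\ne(j',\epsilon')$, because otherwise either the word would not be reduced or we would not have cut it there. Thus Lemma~\ref{lem:chain} applies to the pieces, and the word is non-trivial in $\Gamma$. Moreover, since the $L_j$ are convex cocompact, the word length of a piece $\gamma$ is at most a fixed multiple of $\dist(o,\gamma o)$. So the same lemma shows that $M$ is convex cocompact.

Finally, the limit set of the free product $M$ is disconnected, so it differs from $\partial Z$, and $M$ has infinite index in $\Gamma$.
\end{proof}

\section{Dehn filling quotients of the five-punctured sphere}\label{sec:mcg}
We now turn to mapping class groups, and prove Corollary~\ref{corintro:qcerf} and Theorem~\ref{thmintro:mcg}.

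\begin{notation}\label{notation:S5}
Let $G$ be the pure mapping class group of $S_5$, let $N$ be a positive multiple of $5$, and let $G_N=G/DT_N$. For a curve $c$, let $T_c$ be the Dehn twist around it and let $H_c\le G_N$ be the image of $\Stab{G}{c}$. We use the same letter for an element of $G$ and for its image in $G_N$.

Every curve cuts off two punctures, and this pair determines its $G$-orbit. Place the punctures in cyclic order on the equator. For $i\in\Z/5\Z$, let $c_i$ be the curve surrounding the equatorial arc from the $i$-th to the $(i+1)$-th puncture, and set $t_i=T_{c_i}$. We complete $c_1,\ldots,c_5$ to a set of orbit representatives $c_1,\ldots,c_{10}$, and write $H_i=H_{c_i}$.
\end{notation}

\noindent The twists $t_1,\ldots,t_5$ form a basis of the abelianisation $\Z^5$ of $G$. The curve $c_{i+3}$ is disjoint from both $c_i$ and $c_{i+1}$, so that
\begin{equation}\label{eq:in_stab}
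\langle t_i,t_{i+1}\rangle\le H_{i+3}\qquad\text{for all }i\in\Z/5\Z.
\end{equation}
The lantern relation gives $t_1t_2=t_4T_d^{-1}$ for a curve $d$ disjoint from $c_4$, and therefore
\begin{equation}\label{eq:lantern}
(t_1t_2)^N=1\quad\text{in }G_N.
\end{equation}

\subsection{The geometry of \texorpdfstring{$G_N$}{GN}}
For sufficiently divisible $N$, hyperbolicity and relative hyperbolicity of $G_N$ go back to \cite{DHS}. Since we also need a complex structure, we derive them from the classical uniformisation of moduli space.

\begin{prop}\label{prop:geometry}
The group $G_N$ acts geometrically and holomorphically on a complex surface $W$, equipped with a $\mathrm{CAT}(-1)$ metric, in such a way that:
\begin{enumerate}[label=(\roman*)]
\item\label{geo1} some finite-index subgroup $\Gamma\le G_N$ acts freely, and $\Gamma\backslash W$ is projective;
\item\label{geo2} for every curve $c$, the fixed set $W_c$ of $T_c$ is a smooth complex curve, whose stabiliser is $H_c$ and acts cocompactly on it;
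\item\label{geo3} the sets $W_{c_1},\ldots,W_{c_{10}}$ lie in distinct orbits, two distinct sets $W_c$ share at most one point, and no point lies in three of them.
\end{enumerate}
In particular, $G_N$ is hyperbolic relative to $\{H_1,\ldots,H_{10}\}$.
\end{prop}

\begin{proof}
The group $G$ is the fundamental group of the moduli space $\mathcal M_{0,5}$. The Deligne--Mumford compactification $\ov{\mathcal M}_{0,5}$ is a smooth projective surface, whose boundary consists of ten smooth curves $D_c$ with normal crossings, one for each orbit of curves. A meridian around $D_c$ represents $T_c$. Furthermore, the part of a tubular neighbourhood of $D_c$ that lies in $\mathcal M_{0,5}$ has fundamental group $\Stab{G}{c}$.

Let $\mathcal O_N$ be the orbifold structure on $\ov{\mathcal M}_{0,5}$ with cone order $N$ along each $D_c$. Its fundamental group is $G_N$, and we let $W$ be its universal cover. Every pair of disjoint curves is the image of $\{c_1,c_3\}$ under a mapping class, so all local groups inject into the abelianisation $(\Z/N\Z)^5$ of $G_N$. Hence $W$ is a complex manifold, and the commutator subgroup $\Gamma$ of $G_N$ acts freely on it. The quotient $\Gamma\backslash W$, which is one of the surfaces studied by Hirzebruch \cite{Hirzebruch}, is finite over $\ov{\mathcal M}_{0,5}$ and hence projective. This proves \ref{geo1}.

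By the theorem of Deligne and Mostow for the weights $(\frac25,\frac25,\frac25,\frac25,\frac25)$ \cite{DM}, the universal cover of $\mathcal O_5$ is $\HH^2_\CC$, which we scale to have curvature at most $-1$. The preimage of the boundary is a locally finite union of complex lines. Two of them which meet are the mirrors of commuting complex reflections, and so are orthogonal. For general $N$, the natural map $\mathcal O_N\to\mathcal O_5$ lifts to an equivariant covering $W\to\HH^2_\CC$ branched along these lines, which has the local form $(z,w)\mapsto(z^a,w^b)$ with $a,b\in\{1,N/5\}$. A covering of this form, branched along orthogonal totally geodesic submanifolds of codimension two, inherits any non-positive upper curvature bound; see \cite[Section 4.4]{Gromov} and \cite[Section 3]{Allcock}. Thus the pulled-back length metric on $W$ is locally $\mathrm{CAT}(-1)$. It is complete because the action is cocompact, and $W$ is simply connected, so $W$ is $\mathrm{CAT}(-1)$.

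The twist $T_c$ fixes pointwise a connected component of the preimage of $D_c$. This component is a smooth complex curve, its stabiliser is $H_c$, and its quotient by $H_c$ is the compact curve $D_c$. In the orbifold charts one sees that it is open and closed in $W_c$. Since $W_c$ is convex, hence connected, the two coincide, and \ref{geo2} follows. As the $D_c$ have normal crossings, no point lies in three of the sets $W_c$, and two distinct ones have discrete intersection. This intersection is also convex, so it contains at most one point. This proves \ref{geo3}, and the last assertion follows from Lemma~\ref{lem:relhyp}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{corintro:qcerf}]
In the cyclic sequence $c_1,c_3,c_5,c_2,c_4$, consecutive curves are disjoint. The corresponding two twists generate a finite subgroup of $G_N$, so they have a common fixed point in $W$. These five points are distinct by Proposition~\ref{prop:geometry}.\ref{geo3}, and they are the vertices of a geodesic pentagon whose sides lie in the convex sets $W_{c_i}$. It projects to an algebraic polygon in $\Gamma\backslash W$, with curves $(\Gamma\cap H_i)\backslash W_{c_i}$ and side groups $\Gamma\cap H_i$. These groups are quasiconvex, and they have disjoint limit sets by Lemma~\ref{lem:relhyp}. Hence $\Gamma$ has a non-separable quasiconvex subgroup by Theorem~\ref{thmintro:criterion}.\eqref{item:crit1}. Since $\Gamma$ has finite index in $\MCG(S_5)/DT_N$, we conclude by Remark~\ref{rem:overgroup}.
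\end{proof}

\subsection{The pentagon equation}
For the pentagon above, there is an explicit counterpart of Claim~\ref{claim:relation}. Let $\hat F_2$ be the free profinite group on $x$ and $y$. Given $f\in\hat F_2$ and two elements $a,b$ of a profinite group, $f(a,b)$ denotes the image of $f$ under the continuous homomorphism such that $x\mapsto a$ and $y\mapsto b$. In particular, $f(a,b)$ makes sense in an arbitrary group as soon as $\langle a,b\rangle$ is finite, and then $\phi(f(a,b))=f(\phi(a),\phi(b))$ for every homomorphism $\phi$.

\begin{thm}[Drinfeld, Ihara \cite{Drinfeld,Ihara91,Ihara94}]\label{thm:ihara}
For every $\lambda\in\hat\Z^\times$ there exists $f\in\hat F_2$ such that:
\begin{enumerate}[label=(\alph*)]
\item\label{ihara1} $x^\lambda f^{-1}y^\lambda f$ is conjugate to $(xy)^\lambda$ in $\hat F_2$;
\item\label{ihara2} $f(t_1,t_2)\,f(t_3,t_4)\,f(t_5,t_1)\,f(t_2,t_3)\,f(t_4,t_5)=1$ in $\hat G$.
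\end{enumerate}
\end{thm}

\noindent To match this with the references, choose $\sigma\in\Gal(\ov\Q/\Q)$ with cyclotomic character $\lambda$. It acts on $\hat F_2=\hat\pi_1(\mathbb P^1-\{0,1,\infty\})$ by $x\mapsto x^\lambda$ and $y\mapsto f^{-1}y^\lambda f$, where $(\lambda,f)$ is the image of $\sigma$ in the Grothendieck--Teichm\"uller group. Item~\ref{ihara1} describes the action of $\sigma$ on the inertia group at $\infty$. Item~\ref{ihara2} is the pentagon relation, usually numbered (III) and written with $x_{i,i+1}$ in place of $t_i$; see also \cite{HarbaterSchneps}.

The next lemma shows that item~\ref{ihara1} has no discrete analogue in $G_N$, unless $\lambda\equiv\pm1\pmod N$.

\begin{lem}\label{lem:loxodromic}
Let $2\le e\le N-2$. For every $b\in G_N$, the element $t_1^e\,b^{-1}t_2^e\,b$ has infinite order.
\end{lem}

\begin{proof}
Forgetting the fifth puncture maps $G$ onto the pure mapping class group of the four-punctured sphere, which is free on the images $x,y$ of $t_1,t_2$. Each Dehn twist is sent to the identity or to a conjugate of $x$, $y$, or $(xy)^{-1}$. We get a homomorphism from $G_N$ to the triangle group
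$$\Delta=\langle x,y\mid x^N,\ y^N,\ (xy)^N\rangle,$$
and it suffices to show that $x^eb^{-1}y^eb$ has infinite order for every $b\in\Delta$.

Set $\alpha=\pi/N$. The group $\Delta$ preserves the tiling of the real hyperbolic plane by equilateral triangles with angles $\alpha$. The generators $x$ and $y$ act as rotations by $2\alpha$, in the same direction, around two adjacent vertices, which lie in distinct $\Delta$-orbits. By the hyperbolic law of cosines, the edge length $d_0$ of the tiling satisfies
$$\sin^2\alpha\,(1+\cosh d_0)=1+\cos\alpha.$$
The discs of radius $d_0/2$ around the vertices are inscribed in the cells of the dual tiling, so distinct vertices are at distance at least $d_0$. Hence $x^e$ and $b^{-1}y^eb$ are rotations by $2e\alpha$, in the same direction, around two points at some distance $d\ge d_0$. A suitable lift of their product to $\mathrm{SL}_2(\R)$ has half-trace
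$$\cos^2(e\alpha)-\sin^2(e\alpha)\cosh d=1-\sin^2(e\alpha)\,(1+\cosh d).$$
Since $\sin(e\alpha)\ge\sin(2\alpha)=2\sin\alpha\cos\alpha$, this is at most $1-4\cos^2\alpha\,(1+\cos\alpha)$, which is less than $-1$ because $N\ge5$. So the product is loxodromic.
\end{proof}

\subsection{All long fillings}
We can now prove Theorem~\ref{thmintro:mcg}, in a form that exhibits an element lying in every finite-index subgroup. Since $5$ divides $N$, there is $\lambda\in\hat\Z^\times$ whose residue $e$ modulo $N$ satisfies $2\le e\le N-2$. Fix such a $\lambda$, and let $f$ be given by Theorem~\ref{thm:ihara}.

\begin{thm}\label{thm:explicit}
The following holds for all sufficiently long fillings $\pi\colon G_N\to Q$ such that every $\pi(H_i)$ is finite. Set $\bar t_i=\pi(t_i)$. Then $Q$ is hyperbolic, and
$$u=f(\bar t_1,\bar t_2)\,f(\bar t_3,\bar t_4)\,f(\bar t_5,\bar t_1)\,f(\bar t_2,\bar t_3)\,f(\bar t_4,\bar t_5)$$
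is a non-trivial element of $Q$ which is trivial in every finite quotient of $Q$.
\end{thm}

\begin{proof}
Let $B\subset H_4$ be the finite set that Lemma~\ref{lem:short_sides} provides for the indices $4,1,3,5,2$. By Lemma~\ref{lem:loxodromic}, the finite set
$$A=\left\{\left(t_1^e\,b^{-1}t_2^e\,b\right)^N\ :\ b\in B\right\}$$
does not contain the identity. We require the filling to be long enough for Lemma~\ref{lem:short_sides} to apply, and for Theorem~\ref{thm:osin} to apply with this set $A$. In particular $Q$ is hyperbolic and $1\notin\pi(A)$.

By \eqref{eq:in_stab}, each subgroup $\langle\bar t_i,\bar t_{i+1}\rangle$ is finite, so $u$ is well-defined. Let $\phi$ be a homomorphism from $Q$ to a finite group. The composition of $\phi$ with the quotient map $G\to Q$ extends to $\hat G$, and it sends the left-hand side of Theorem~\ref{thm:ihara}.\ref{ihara2} to $\phi(u)$. Hence $\phi(u)=1$.

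Suppose towards a contradiction that $u=1$. Again by \eqref{eq:in_stab}, the five factors of $u$ lie in the images of $H_4$, $H_1$, $H_3$, $H_5$ and $H_2$, in this order. Lemma~\ref{lem:short_sides} then gives $b\in B$ such that $f(\bar t_1,\bar t_2)=\pi(b)$. Now evaluate Theorem~\ref{thm:ihara}.\ref{ihara1} in the finite group $\langle\bar t_1,\bar t_2\rangle$. Since the orders of $\bar t_1$ and $\bar t_2$ divide $N$, we find that $\pi(t_1^e\,b^{-1}t_2^e\,b)$ is conjugate to a power of $\bar t_1\bar t_2$. By \eqref{eq:lantern} its $N$-th power is trivial, which contradicts that $1\notin\pi(A)$.
\end{proof}

\begin{rem}[Torsion-free examples]
In contrast with the fillings of Theorem~\ref{thmintro:criterion}.\eqref{item:crit2}, some of those in Theorem~\ref{thmintro:mcg} are virtually torsion-free. Take $N=5$, so that $G_N$ is a lattice in $\mathrm{PU}(2,1)$. Let $K\unlhd G_N$ be a torsion-free finite-index subgroup avoiding a sufficiently large finite set, and let $K_i=K\cap H_i$. By \cite[Corollary 4.4]{MS}, each finite subgroup of the filling $Q$ is either the image of a finite subgroup of $G_N$, or conjugate into some $H_i/K_i$. In both cases it injects into $G_N/K$. Hence the image of $K$ in $Q$ is a torsion-free hyperbolic group which is not residually finite.
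\end{rem}

\end{document}
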